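\documentclass[11pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pn}{\mathcal{P}_n}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\gd}{\hat g}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wk}{\mathrm{wk}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
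\newcommand{\rem}{\mathrm{rem}}

\title[Dust as a limit of black holes]{Dust spacetimes as limits of vacuum spacetimes with many black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every real-analytic solution of the Einstein-dust equations on the three-torus with positive density is, for a short time, a limit of smooth vacuum spacetimes. The $n$-th spacetime contains $n^3$ small black holes. They follow flow lines of the dust and together carry all of its mass. No symmetry or smallness is assumed, and the time interval does not depend on $n$. We construct metrics whose Einstein tensor is exponentially small in the number of black holes, and then correct them to exact solutions. As a byproduct, all time slices converge in the Gromov-Hausdorff and intrinsic flat senses.
\end{abstract}

\maketitle

\section{Introduction}

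\subsection{Motivation}
Cosmology models matter as dust, although the matter in question consists of compact bodies separated by empty space. The Einstein equations are non-linear, so this substitution needs a justification. Black holes provide the cleanest test, since no matter model is then involved at all. Can a vacuum spacetime with a great many small black holes \emph{evolve} like dust?

Benko and Stavrov Allen \cite{BS} study the question at one instant of time. They show that Brill-Lindquist metrics whose sources form a Riemann sum converge, in the intrinsic flat sense, to the metric of a dust cloud. They close by asking whether spacetime evolutions can converge as well. Their evidence is extremally charged dust, where nothing moves and the field equations are linear. In this paper we prove a convergence theorem for evolutions, for uncharged dust moving under its own gravity.

\subsection{Earlier work}
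Lindquist and Wheeler \cite{LW} argued by an approximate matching that a regular lattice of black holes should expand like a Friedmann universe. The review \cite{BHL} describes the numerical and perturbative work that followed. For initial data, a continuum limit on $S^3$ was established by Korzy\'nski \cite{Ko}, and the jump of scalar curvature under limits is studied in general by Wan \cite{Wan}.

The closest result for the evolution problem is due to Hintz \cite{Hi}, who glues a small Kerr black hole along a timelike geodesic of a vacuum spacetime. Static solutions with added small black holes are constructed in \cite{LR}. In these works the added mass tends to zero, so the limit is again vacuum. Limits of vacuum spacetimes which are not vacuum arise from high-frequency gravitational waves \cite{Bu,HL}. The effective matter is then trace-free (see also \cite{GW}), which excludes dust. We know of no earlier proof that an inhomogeneous dust spacetime is a limit of four-dimensional vacuum spacetimes.

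\subsection{Dust spacetimes and their discretizations}

\subsubsection{The setting}
Let $\T=(\R/2\pi\Z)^3$ and $\Lambda\in\R$. We consider a real-analytic solution of
\begin{equation}\label{dust}
G(\gd)+\Lambda\gd=8\pi\rho\,U\otimes U,\qquad \gd(U,U)=-1,\qquad \rho>0,
\end{equation}
near an analytic spacelike hypersurface $\T$. By Moser's argument \cite{Mo} we may choose analytic coordinates $x$ on $\T$ in which the flux of $\rho U$ is a constant multiple $\mu\,dx$ of the volume form. We transport them along $U$ and let $t$ be proper time. Dust moves on geodesics and its mass is conserved, so
\begin{equation}\label{comoving}
U=\p_t,\qquad \gd_{00}=-1,\qquad \p_t\gd_{0j}=0,\qquad \rho\sqrt{-\det\gd}=\mu .
\end{equation}
For odd $n$ put
$$d=2\pi/n,\qquad m=\mu d^3,\qquad \Pn=d\,\Z^3/2\pi\Z^3\subseteq\T .$$
Each cell of the lattice $\Pn$ contains dust of mass $m$. We want to replace this dust by a black hole of mass $m$.

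\subsubsection{Difficulties}
The total mass does not tend to zero, so the black holes cannot be inserted one at a time into a fixed background. Moreover, a fixed time interval is of length about $1/m$ in the natural units of one black hole. Standard energy estimates allow errors to grow by a factor $e^{Ct/m}$ over such an interval.

\subsubsection{The plan}
We accept this growth, and construct an approximate solution with error $e^{-c/m}$. As in Neishtadt's averaging theorem \cite{Ne}, the error is halved about $1/m$ times, and each time the domain of holomorphy in $t$ shrinks by about $m$.

Each step solves two linear problems, and neither may lose derivatives. Near a black hole we solve a stationary problem with functions that are holomorphic in the radius across the horizon (Section \ref{sec:near}). Away from the black holes we invert the wave operator by integrating from the corners of a square in complex time, a device familiar from the splitting of separatrices \cite{GL}. Shrinking analytic weights of Cauchy-Kovalevskaya type let us keep the black holes at fixed coordinate positions (Section \ref{sec:spaces}). The division into near and far regions, and the modulation of mass and spin, follow \cite{GrW,Hi}. The approximate metrics are defined in Section \ref{sec:ansatz}, improved in Section \ref{sec:iteration} and corrected in Section \ref{sec:exact}.

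\subsection{Main results}

\begin{theorem}\label{main}
Let $\gd$ be a real-analytic solution of \eqref{dust} near $\{0\}\times\T$, written as in \eqref{comoving}. There exist $T>0$, $r_1\in(1,2)$, $C$ and a sequence $\e_n\to0$ with the following property. For all large odd $n$ there is a smooth Lorentzian metric $g_n$ on
$$M_n=[-T,T]\times\Sigma_n,\qquad \Sigma_n=\T\smallsetminus\bigcup_{p\in\Pn}B(p,r_1m),$$
such that:
\begin{enumerate}
\item $\mathrm{Ric}(g_n)=\Lambda g_n$. The slices $t=\mathrm{const}$ are spacelike and $\{-T\}\times\Sigma_n$ is a Cauchy surface. The $n^3$ boundary cylinders are spacelike future boundaries foliated by trapped spheres.
\item Fix $t_0\in[-T,T]$ and $p\in\Pn$, and use coordinates $\tau=(t-t_0)/m$, $y=(x-p)/m$. On bounded sets, $m^{-2}g_n$ differs by $o(1)$ in $C^2$ from a metric isometric to the region $r\ge r_1$ of the ingoing Schwarzschild spacetime of mass $1$. This is uniform in $t_0$ and $p$.
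\item With $\delta=\mathrm{dist}(x,\Pn)$, we have everywhere on $M_n$
$$|g_n-\gd|\le C\,\frac m\delta+\e_n,\qquad |\p(g_n-\gd)|\le C\,\frac m{\delta^2}+\e_n .$$
In particular $\|g_n-\gd\|_{W^{1,q}(M_n)}\to0$ for $1\le q<2$.
\end{enumerate}
\end{theorem}

In the language of \cite{BS} we obtain the following.

\begin{corollary}\label{GH}
For every $t\in[-T,T]$, the slices $(\{t\}\times\Sigma_n,g_n)$ converge to $(\{t\}\times\T,\gd)$ in the Gromov-Hausdorff and intrinsic flat senses.
\end{corollary}

\subsection{Conclusions}
The dust in Theorem \ref{main} may have arbitrary density contrast, shear and vorticity. The limit obeys \eqref{dust} with no backreaction term, and its density is that of the masses of the black holes. The theorem has limits too. It concerns analytic, uncharged dust on a torus for a short time. The initial data for $g_n$ are produced by the proof, and we make no claim about the evolution of the particular Brill-Lindquist data in \cite{BS}.

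\medskip
\noindent\emph{Conventions.} Indices $a,b,e$ run from $0$ to $3$, and spatial indices are $i,j$. We use the densities
$$\GG(g)^{ab}=\sqrt{-\det g}\;G^{ab}(g),\qquad \EE(g)^{ab}=\GG(g)^{ab}+\Lambda\sqrt{-\det g}\;g^{ab}.$$
Thus $\EE(\gd)=8\pi\mu\,\p_t\otimes\p_t$, and $E=\EE(g)$ always satisfies the Bianchi identity
\begin{equation}\label{bianchi}
\dv_gE:=\p_aE^{ab}+\Gamma^b_{ae}(g)E^{ae}=0 .
\end{equation}
The constant $C$ and those implied by $\lesssim$ depend only on $\gd$. Subscripts, as in $C_B$, show further dependence. The constant in $O(d)$ may depend on all parameters except $n$, and $n$ is always large relative to those parameters. We fix $s=20$.

\section{An individual point source: the stationary problem}\label{sec:near}

In this section $y=r\omega$ with $\omega\in S^2$, and
$$g_S=-d\tau^2+|dy|^2+\tfrac2r(d\tau+dr)^2 .$$
Tensors are identified with their components in the coordinates $(\tau,y)$. They are \emph{stationary} if these do not depend on $\tau$.

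\subsection{Functions which are holomorphic across the horizon}
On stationary functions
\begin{equation}\label{legendre}
r^2\Box=\p_r\,r(r-2)\p_r+\Delta_{S^2}=\p_\zeta^2+\coth\zeta\,\p_\zeta+\Delta_{S^2},\qquad r=1+\cosh\zeta .
\end{equation}
Ellipticity fails at $r=2$, so we go around this point. Fix a smooth even function $\varphi$ with $|\varphi'|\le\frac12$, positive on $(-1,1)$ and zero elsewhere. Let $\mathcal C$ be the curve $\mathrm{Im}\,\zeta=\varphi(\mathrm{Re}\,\zeta)$, and let $\D$ be the image of $\{|\mathrm{Im}\,\zeta|<\varphi(\mathrm{Re}\,\zeta)\}$ in the $r$-plane. Then $\D\cap\R=(r_-,r_+)$ with $1<r_-<2<r_+<3$. In the $r$-plane, $\mathcal C$ comes in along $[r_+,\infty)$, runs once around $\p\D$, and goes back out. The operator \eqref{legendre} is elliptic on $\mathcal C\times S^2$. We fix $r_1\in(r_-,2)$.

For $-1\le k\le3$, let $\N^k$ be the Hilbert space of functions on $(\overline\D\cup[r_+,\infty))\times S^2$ which are holomorphic in $r\in\D$, with norm
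$$\|f\|^2_{\N^k}=\sum_{|\alpha|\le s+k}\int_{\mathcal C\times S^2}|r|^{-2(k+1-|\alpha|)_+}\,|\p_y^\alpha f|^2\,|r|^2|dr|\,d\omega .$$
Here $\p_y=\omega\p_r+r^{-1}\nabla_{S^2}$, and boundary values are taken in the Hardy space sense. Elements of $\N^k$ grow more slowly than $r^{k-1/2}$ on average. All our cut-off functions will be constant for $|r|\le3$.

\begin{lemma}\label{scalar}
For $k=-1,0,1$ the operator $\Box:\N^{k+2}\to\N^k$ is onto, and its kernel has dimension $(k+2)^2$.
\end{lemma}

\begin{proof}
Expand in spherical harmonics of degree $\ell$, and put $\lambda^2=\ell(\ell+1)$. We first work in $L^2(\mathcal C)$ with weight $|r|^{-k-3/2}$. For large $\ell$, the equation $(\p_\zeta^2-\lambda^2)v=F$ is solved by
$$v(\zeta)=-\frac1{2\lambda}\Big(\int_{-\infty}^\zeta e^{-\lambda(\zeta-\zeta')}F\,d\zeta'+\int_\zeta^\infty e^{-\lambda(\zeta'-\zeta)}F\,d\zeta'\Big).$$
If $F$ is even and holomorphic between $\pm\mathcal C$, so is $v$. Young's inequality gives $\lambda^2\|v\|+\lambda\|v'\|+\|v''\|\lesssim\|F\|$. The term $\coth\zeta\,v'$ is again even and holomorphic, and its norm is $\lesssim\|F\|/\lambda$. A Neumann series therefore inverts \eqref{legendre} for all large $\ell$, with the same estimate.

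For each remaining $\ell$, the point $r=2$ is regular singular with exponents $0,0$. Frobenius' method gives a solution holomorphic there, and it continues to $\overline\D\cup[r_+,\infty)$. The holomorphic homogeneous solutions are the multiples of the Legendre polynomial $P_\ell(r-1)$. The exponents at infinity are $\ell$ and $-\ell-1$. By variation of constants and Hardy's inequality, our solution has the required growth, after we subtract a multiple of $P_\ell(r-1)$ when $\ell>k+\frac32$.

Elliptic estimates on dyadic shells now control the derivatives of order at most $k+3$, and elliptic estimates on unit balls control the rest. The kernel consists of the modes with $\ell\le k+1$.
\end{proof}

\subsection{The linearized Einstein equations}
Put $KY=\Lie_Yg_S$ and $L=D\GG(g_S)$. On stationary vector fields and symmetric tensors we have the complex
\begin{equation}\label{complex}
0\to\N^3\xrightarrow{\ K\ }\N^2\xrightarrow{\ L\ }\N^0\xrightarrow{\ \dv\ }\N^{-1}\to0 .
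\end{equation}
Let $\dot g=(\dot g_1,\dots,\dot g_4)$ be the derivatives at $g_S$ of the Kerr family, in Kerr-Schild form, with respect to mass and angular momentum. They are rational in $r$ and of size $O(r^{-1})$. The four tensors $F=L(\tau\dot g)$ are stationary, divergence-free and of size $O(r^{-2})$.

We use two classical facts about solutions of $Lw=0$ with angular mode $\ell$ on $r>2$; see \cite[Sections IV, V, VIII]{MP} and \cite{ST}.
\begin{itemize}
\item[(F1)] If $\ell\le1$, then $w$ is a combination of the $\dot g$ plus some $\Lie_Yg_S$. No non-zero combination of the $\dot g$ is of the form $\Lie_Yg_S$.
\item[(F2)] If $\ell\ge2$, then each parity has a master function $\Psi$, and $w$ is of the form $\Lie_Yg_S$ when both vanish. For stationary $w$, the function $\Psi$ is a combination of the components of $rw$, $r^2\p w$, $r^3\p^2w$ with coefficients bounded on $r\ge2$. It solves $((1-\frac2r)\Psi')'=V\Psi$, where $V>0$ and $V\sim\ell(\ell+1)r^{-2}$.
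\end{itemize}

\begin{proposition}\label{exact}
In \eqref{complex} the map $\dv$ is onto, and its kernel is $L\N^2\oplus\mathrm{span}\,F$.
\end{proposition}

\begin{proof}
Let $h^0,\dots,h^3$ be the dimensions of the cohomology groups. We determine $h^2$ by counting.

{\sc The Euler characteristic.} Let $Bw$ be the divergence of the trace reversal of $w$, let $K'$ be the trace reversal of $K$, and put $P=-2L+K'B$. The operators
$$BK:\N^3\to\N^1,\qquad P:\N^2\to\N^0,\qquad \dv K':\N^1\to\N^{-1}$$
act on components as $\Box$ (after a trace reversal, in the case of $P$), up to compact terms $O(r^{-2})\p+O(r^{-3})$. By Lemma \ref{scalar} their indices are $4\cdot9$, $10\cdot4$ and $4\cdot1$. Consider the complex with differentials
$$Y\mapsto(KY,BKY),\quad (w,W)\mapsto(Pw-K'W,\,Bw-W),\quad (f,X)\mapsto\dv f-\dv K'X .$$
It is triangular, with the three operators above on the diagonal. In the variables $Bw-W$ and $f-K'X$ it is the direct sum of \eqref{complex} and the identity map of $\N^1$. Hence all $h^k$ are finite, and
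$$h^0-h^1+h^2-h^3=36-40+4=0 .$$

{\sc The groups at the ends.} The Killing fields give $h^0\ge4$. For a tensor $f=\p_r\odot X$ in a fixed angular mode, $\dv f=q$ is a first order system of ordinary differential equations for $X$. It is non-singular at $r=2$, and its exponents at infinity are at most $-2$. So $q\in\N^{-1}$ gives $f\in\N^0$, by Hardy's inequality. The range of $\dv$ is thus dense and of finite codimension, and $h^3=0$.

{\sc The bound $h^1\le8$.} The first cohomology group is a finite-dimensional representation of $SO(3)$, so it suffices to consider solutions $w\in\N^2$ with finitely many modes. Let $\ell\ge2$. A non-zero $\Psi$ which is bounded at $r=2$ increases in modulus, since $V>0$. It therefore grows like $r^{\ell+1}$, which is impossible for $w\in\N^2$. By (F1) and (F2) we get $w=z\cdot\dot g+\Lie_Yg_S$ on $r>2$, with $z\in\C^4$.

Since $w$ is stationary, $X=[\p_\tau,Y]$ is a Killing field, and $Y_0=Y-\tau X$ is stationary. We may assume that $Y_0$ has finitely many modes. Contracting
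$$KY_0=w-z\cdot\dot g-K(\tau X)\in\N^2$$
with $\p_r$ gives a first order system for $Y_0$, non-singular at $r=2$, whose exponents at infinity are $0$ and $1$. Hence $Y_0$ extends to an element of $\N^3$, and the identity persists on $\D$ by analytic continuation. The class of $w$ is determined by the eight parameters $(z,X)$.

{\sc Conclusion.} We now have $h^2\le4$. Suppose $z\cdot F=Lw$ with $w$ stationary. Apply (F1) to the part of $\tau z\cdot\dot g-w$ with $\ell\le1$ and differentiate in $\tau$. This shows that $z\cdot\dot g$ is of the form $\Lie_Yg_S$, so $z=0$. The four classes of $F$ therefore form a basis.
\end{proof}

\subsection{Fitting a source into a given metric}
Near a lattice point the dust metric is close to a constant metric
$$A=-(d\tau+v\cdot dy)^2+|Q\,dy|^2,\qquad Q=Q^T>0,\qquad |Q^{-1}v|<1 .$$
We let $A$ range over a small neighborhood of $\{\gd(0,x):x\in\T\}$ in $\{A_{00}=-1\}$, and put
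$$\Phi_A(\tau,y)=\big(\tau+\chi_2\,v\cdot y,\ Q^{\chi_1}y\big).$$
Here $\chi_1$ and $\chi_2$ rise slowly from $0$ to $1$ as functions of $\log|y|$, first $\chi_1$ and then $\chi_2$, starting at a large radius. Then $\Phi_A$ is a diffeomorphism. It is the identity for $|y|\le3$ and is linear for $|y|\ge R_0$, for some fixed $R_0$. Let $H=H_{A,\nu}$ be the pull-back by $\Phi_A$ of the Schwarzschild metric of mass $1+\nu$, and from now on let $\dot g$ denote the pulled back Kerr derivatives at that mass. Because the transitions are slow and far out, $d\tau$ is uniformly timelike for $H$. These tensors extend holomorphically to nearby complex $A$ and small complex $\nu$. For $|y|\ge R_0$, $H-A$ is homogeneous of degree $-1$.

Fix a cut-off $\chi(y)$, equal to $1$ for $|y|\le R_0$ and to $0$ for $|y|\ge2R_0$. Fix also a smooth positive radial function $\varrho(y)$, constant for $|y|\le3$ and equal to $|y|$ for $|y|\ge R_0$. We write $S^k$ for the class of symbols with $|\p_y^\alpha f|\le C_\alpha\varrho^{k-|\alpha|}$.

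Let $L_x$ and $\dv_x$ be the stationary operators of the metric $H_{\gd(0,x),0}$, and let $F_x$ be the value of its linearized operator $D\GG$ on $\tau\dot g$.

\begin{corollary}\label{nearsolver}
There are bounded operators $\mathcal S_x:\N^0\to\N^2\oplus\C^4$ and $\mathcal T_x:\N^{-1}\to\N^0$, holomorphic in $x$ in a complex neighborhood of $\T$, such that
$$f=L_xw+z\cdot F_x+\mathcal T_x\dv_xf\qquad\text{when } (w,z)=\mathcal S_xf .$$
\end{corollary}

\begin{proof}
For real $x$, pull-back by $\Phi_A$ preserves the spaces $\N^k$, and it changes $\tau\dot g$ by an element of $\N^2$. So Proposition \ref{exact} holds for $L_x$, $\dv_x$ and $F_x$. A real-analytic family $O_x$ of surjections between Hilbert spaces has the real-analytic right inverse $O_x^*(O_xO_x^*)^{-1}$. Apply this first to $\dv_x$, which defines $\mathcal T_x$. Then apply it to $(w,z,q)\mapsto f=L_xw+z\cdot F_x+\mathcal T_xq$. Taking the divergence shows that $q=\dv_xf$.
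\end{proof}

First derivatives of the surrounding metric can be matched by a change of coordinates, provided that the world line is a geodesic.

\begin{lemma}\label{firstorder}
Let $P=(P_0,\dots,P_3)$ be symmetric matrices with $(P_0)_{00}=0$ and $2(P_0)_{0j}=(P_j)_{00}$. There is a stationary tensor $H'P\in S^1$, linear in $P$ and holomorphic in $(A,\nu)$, such that $H'P-y^jP_j\in S^0$ and
$$D\GG(H)\big(\tau\,\p_AH\cdot P_0+H'P\big)=0 .$$
\end{lemma}

\begin{proof}
Write $y^0=\tau$, and let $\Gamma$ be the Christoffel symbols of $A+y^aP_a$ at the origin. The field $Z^e=\frac12\Gamma^e_{ab}y^ay^b$ satisfies $\Lie_ZA=y^aP_a$. The hypothesis says that $\Gamma^e_{00}=0$. So $Z=\tau Z_1+Z_2$ with $Z_1,Z_2$ stationary and $\Lie_{Z_1}A=P_0$.

Differentiating $\Phi_A$ in the direction $P_0$ gives a stationary field $Z_1'$ with $\Lie_{Z_1'}H=\p_AH\cdot P_0$. For $|y|\ge R_0$ the field $Z_1-Z_1'$ is a Killing field of $A$ which is linear in $y$, hence a rotation. It extends to a Killing field of $H$, which we add to $Z_1'$. The Lie derivative of $H$ along $\tau Z_1'+(1-\chi)Z_2$ then has the required form.
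\end{proof}

\section{Function spaces}\label{sec:spaces}

\subsection{Complex time}
Let $\sigma>0$ be small. We work on squares
$$\Omega_{\sigma'}=\{|\mathrm{Re}\,t|+|\mathrm{Im}\,t|<\sigma'\},\qquad \sigma/2\le\sigma'\le\sigma .$$
Let $\Hh$ be the Hilbert space of holomorphic functions on $\Omega_{\sigma'}$ with norm $\|F\|_\Hh^2=|F(0)|^2+\sigma\int_{\p\Omega_{\sigma'}}|F'|^2|dt|$. This norm controls the supremum and makes $\Hh$ an algebra. Restrictions to smaller squares are uniformly bounded. By Cauchy's estimate, a derivative costs a factor $C/\varsigma$ if we shrink the square by $\varsigma$. By scaling, none of these constants depends on $\sigma$.

\begin{lemma}\label{ode}
If $\lambda\neq0$ makes an angle of at most $\pi/8$ with the imaginary axis, then $\p_t+\lambda$ has a right inverse $I_\lambda$, holomorphic in $\lambda$, with
$$|\lambda|\,\|I_\lambda F\|_\Hh+\|\p_tI_\lambda F\|_\Hh\lesssim\|F\|_\Hh .$$
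For real $\lambda\ge0$ there is a right inverse with the same bound, and with $\lambda+1/\sigma$ in place of $|\lambda|$.
\end{lemma}

\begin{proof}
Let $t_*$ be the corner $i\sigma'$, $-i\sigma'$ or $-\sigma'$, according as $\mathrm{Im}\,\lambda$ is positive, negative or zero. Put $v(t)=\int_{t_*}^te^{-\lambda(t-t')}F'(t')\,dt'$. Along both boundary paths from $t_*$ to the opposite corner, the kernel decays at rate at least $|\lambda|/3$. Young's inequality gives $|\lambda|\|v\|_{L^2}\lesssim\|F'\|_{L^2}$ on the boundary. Since $v'=F'-\lambda v$, we get $\|v\|_\Hh\lesssim\|F\|_\Hh$. Set $I_\lambda F=(F-v)/\lambda$, whose derivative is $v$. For $0\le\lambda\le1/\sigma$ use $\int_0^te^{-\lambda(t-t')}F\,dt'$ instead.
\end{proof}

\subsection{Norms adapted to the lattice}
A family $(F_p)_{p\in\Pn}$ of functions of $t$ can be written as $F_p=\sum_\theta e^{i\theta\cdot p}F_\theta$, with $\theta\in\Z^3\cap(-\frac n2,\frac n2)^3$. We put
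\begin{equation}\label{bloch}
\|F\|=\sum_\theta\big\|e^{\kappa(1-t)|\theta|}F_\theta\big\|_\Hh .
\end{equation}
If $F_p$ also depends on $y$, then any norm in $y$, such as $\N^k$ or $S^k$, is applied to the $\Hh$-valued functions $e^{\kappa(1-t)|\theta|}F_\theta$ and then summed over $\theta$. We keep the same name for the resulting norm.

The functions $e^{-\kappa(1-t)\lambda}$, $\lambda\ge0$, are bounded in $\Hh$. Hence product estimates in $y$ carry over to these norms, with constants independent of $n$. An operator family which is holomorphic in $p$ for $|\mathrm{Im}\,p|<3\kappa$ acts boundedly, as one sees from its Fourier series. The weight turns $\p_t$ into $\p_t+\kappa|\theta|$. Cauchy's estimate therefore remains valid when $\varsigma\lesssim d$, as do the bounds for $F(t)\mapsto F((1-\varsigma/\sigma)t)$. The constant $\kappa>0$ is small and depends only on $\gd$. It is chosen so that $\gd$, the operators of Corollary \ref{nearsolver} and the symbols in Lemma \ref{farsolver} are holomorphic in such a strip.

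For functions on $\Omega_{\sigma'}\times\T$ we need a norm which allows structure both at scale $d$ and at scale $m$. We define
$$\|f\|=\sum_\theta\Big(\sum_{\xi\in\theta+n\Z^3}W(\xi)^2\,\big\|e^{\kappa(1-t)|\theta|}\hat f(\cdot,\xi)\big\|_\Hh^2\Big)^{1/2},$$
where
$$W(\xi)=\min\big\{\langle d\xi\rangle^s,\ (d/m)^{1/2}\langle d\xi\rangle\langle m\xi\rangle^{s-1}\big\}.$$
For $k>0$ let $\|f\|_k=\sum_{|\alpha|\le k}\|\p_{t,x}^\alpha f\|$ and $\|f\|_{-k}=\|\langle D_x\rangle^{-k}f\|$. Functions on $\Pn$ are identified with their trigonometric interpolants.

The ball $|x-p|\le d/4$ is called a \emph{cell}, and in it $y=(x-p)/m$. A family of functions supported in the cells is also regarded as one function on $\T$. Let $\U$ be the space of families of functions on the cells with norm
$$\sum_{|\alpha|\le s-2}\sup|\p_y^\alpha f|+\sum_{1\le|\alpha|\le s}\|\varrho^{-3/4}\p_y^\alpha f\|_{L^2(dy)} .$$
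By the Leibniz rule $\U$ is an algebra containing $S^0$, and
\begin{equation}\label{tails}
S^{-1}\U\subseteq\N^0,\qquad S^{-2}\U\subseteq\N^{-1}.
\end{equation}
In both inclusions, the part of the norm coming from $|y|\ge R$ gains a factor $R^{-1/4}$.

\begin{lemma}\label{algebra}
\
\begin{enumerate}
\item The norm $\|\cdot\|$ controls the supremum and the restriction to $\Pn$. We have $\|ff'\|\lesssim\|f\|\|f'\|$ and $\|ff'\|_{-1}\lesssim\|f\|_1\|f'\|_{-1}$.
\item $\|f\|_\U\lesssim\|f\|$. Moreover $\|\p_y^\alpha f\|_{L^2(|y|\le R)}\lesssim\|f\|$ for $1\le|\alpha|\le s$, if $n$ is large relative to $R$.
\item Let $N$ and $q$ be supported in the cells, and put $\|N\|_*=\|\p_yN\|_{H^{s-1}(dy)}$. Then
$$\|N\|\lesssim\|N\|_*,\qquad \|N\|_{-1}\lesssim d\,\|N\|_*,\qquad \|m^{-1}q\|_{-1}\lesssim\|q\|_{H^{s-1}(dy)},$$
$$\|m^{-1}q\|_{-2}\lesssim d\,\big(\|q\|_{H^{s-1}(dy)}+\sup\varrho^2|q|\big).$$
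\item If $f=\phi_p((x-p)/d)$ is supported in the cells, then $\|f\|+d^{-1}\|f-\int\phi_p\|_{-1}\lesssim\|\phi\|_{H^s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $W(\xi+\xi')\lesssim W(\xi)+W(\xi')$ and $\sum_{\xi\in\theta+n\Z^3}W^{-2}\lesssim1$. Part (1) follows from the Cauchy-Schwarz and Young inequalities, together with $\langle\xi+\xi'\rangle^{-1}\lesssim\langle\xi\rangle\langle\xi'\rangle^{-1}$.

By Parseval's identity, the first entry of $W$ gives the $H^s$ norm on a period cube in the variable $x/d$. The second gives $\|\p_yf\|_{H^{s-1}(dy)}+\frac md\|f\|_{L^2(dy)}$. Split $f$ according to which entry is smaller. The first piece has $|\p_yf|\lesssim m/d$, and $\|\p_y^\alpha f\|_{L^2(dy)}\lesssim(m/d)^{1/2}$ for $2\le|\alpha|\le s$, relative to $\|f\|$. This proves (2), and the first bounds in (3) and (4).

All frequencies $\xi\ne\theta$ in $\theta+n\Z^3$ have $|\xi|\gtrsim1/d$, and for them the remaining bounds follow from Parseval's identity. At $\xi=\theta$ we have $W\approx1$, and the Fourier coefficient is at most $C(m/d)^3$ times the $L^1(dy)$ norm. Since $m=\mu d^3$, this gives (3). In (4) the coefficient is $\hat\phi_\theta(d\theta)=\hat\phi_\theta(0)+O(d|\theta|)$.
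\end{proof}

Analytic functions of small perturbations of $\gd$ or $H$ are defined in these algebras by their power series, and depend holomorphically on the perturbation.

\subsection{The space of errors}
Our metrics live on the torus with each ball $|y|<r_+$ replaced by $\overline\D\times S^2$. For a function $E$ on this space we put
$$\|E\|=\|(1-\chi)E\|+\|\chi E\|_{\N^0},\qquad \|E\|_{-1}=\|(1-\chi)E\|_{-1}.$$
For large $R$ let $\eta_R(y)$ be a logarithmic cut-off. It equals $1$ for $|y|\le R$ and $0$ for $|y|\ge R^2$, and $|\p^\alpha\eta_R|\lesssim\varrho^{-|\alpha|}/\log R$ for $\alpha\ne0$. In each cell let $\bar E$ be the average of $E$ over $R^2\le|y|\le2R^2$. The \emph{splitting at scale $R$} is
$$E^{\inn}=\eta_R(E-\bar E),\qquad E^{\out}=(1-\eta_R)E+\eta_R\bar E .$$
The function $E^{\out}$ extends to all of $\T$, and it depends only on the values of $E$ for $|y|\ge R$. Hardy's inequality bounds $(E-\bar E)/\varrho$ by $\p_yE$ in $L^2(|y|\le2R^2)$. Together with Lemma \ref{algebra} this gives, uniformly in $R$,
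\begin{equation}\label{split}
\|E^{\inn}\|_{\N^0}+\|E^{\out}\|+\log R\,\|(\p_y\eta_R)(E-\bar E)\|_{\N^{-1}}\lesssim\|E\| .
\end{equation}

\section{Lattices of point sources: the approximate metrics}\label{sec:ansatz}

\subsection{The definition}
The unknown is $u=(\gamma-\gd,\nu,w,\beta)$. The first entry describes a metric $\gamma$ on $\Omega_{\sigma'}\times\T$ for which the lattice lines are unit speed geodesics:
\begin{equation}\label{geodesic}
\gamma_{00}=-1,\qquad 2\p_t\gamma_{0j}=\p_j\gamma_{00}\qquad\text{at all }p\in\Pn .
\end{equation}
The other entries are families indexed by $p$. The numbers $\nu_p$ adjust the masses and do not depend on $t$. The functions $\beta_p(t)\in\C^4$ modulate mass and spin. The tensors $w_p(t,y)$ are supported in $|y|\le R^8$, where $R$ is a parameter. We use a strong and a weak norm:
$$\|u\|=\|\gamma-\gd\|_2+\|\nu\|+\sum_{k=0}^2\|(m\p_t)^kw\|_{\N^{2-k}}+\|\beta\|+\|\p_t\beta\|+\|m\p_t^2\beta\|,$$
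$$\|u\|_{\wk}=\e(u)+\|\p_t^2(\gamma-\gd)\|_{-1},\qquad\text{where }\ \e(u)=\|\gamma-\gd\|_1+\|\nu\| .$$

In the cell at $p$ put $\rr=m\varrho(y)$, $A(t)=\gamma(t,p)$ and $P_a(t)=\p_a\gamma(t,p)$. The norm controls only one time derivative of $P$, so we smooth it:
$$P^\sharp(t,y)=P\big((1-\rr/\sigma)t\big),\qquad \gamma^{\rem}=\gamma-A-(x-p)^jP_j^\sharp .$$
By Cauchy's estimate, $\rr^{-1}(P^\sharp-P)$, $\p P^\sharp$ and $\rr\,\p^2P^\sharp$ lie in $S^0$, with norms $\lesssim\|\gamma\|_2$. Here and below $\p=\p_{t,x}$. By \eqref{geodesic}, Lemma \ref{firstorder} applies to $P$ and $P^\sharp$. With $H=H_{A,\nu}$ we set
\begin{equation}\label{ansatz}
g^{\mathrm{cell}}=H+m\,(H'P^\sharp+\beta\cdot\dot g)+(1-\chi)\gamma^{\rem}+m^2w .
\end{equation}
Let $\psi$ be a fixed cut-off function of $(x-p)/d$, supported in the cell and equal to $1$ for $|x-p|\le d/8$. Finally, define
$$g(u)=\psi g^{\mathrm{cell}}+(1-\psi)\gamma,\qquad E(u)=\EE(g(u)).$$

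\subsection{The Einstein tensor}
The curvature of $g(u)$ is of size $m^{-2}$, but $E(u)$ is bounded. The next lemma shows this, and also shows where the dust comes from: it is the error made by cutting off the Newtonian tails.

\begin{lemma}\label{structure}
Let $\|u\|\le B$, and let $\e(u)$ be less than a small constant depending only on $\gd$. Then
\begin{equation}\label{decomp}
E(u)=(1-\chi)\EE(\gamma)+\Theta+N+O(d).
\end{equation}
All terms are holomorphic in $u$, and $O(d)$ bounds the last term and its derivative in $u$. Furthermore:
\begin{enumerate}
\item $\Theta=\mu\,\phi((x-p)/d;A,\nu)$, where $\phi$ is smooth, supported in an annulus, analytic in $(A,\nu)$, and $\int\phi=-8\pi(1+\nu)\,\p_t\otimes\p_t$.
\item $N$ and $DN$ are bounded by $C_B$ in $\N^0$. For a variation $\delta\gamma$,
\begin{align*}
\|DN\,\delta\gamma\|_{\N^0}&\le C\|\delta\gamma\|_2+C_B\|\delta\gamma\|_1,\\
\|(1-\eta_R)DN\,\delta\gamma\|_{\N^0}&\le CR^{-1/4}\|\delta\gamma\|_2+C_B\|\delta\gamma\|_1 .
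\end{align*}
\item For a variation $\delta u=(0,0,\delta w,\delta\beta)$, the $\N^0$ norm of $DN\,\delta u-L_p\delta w-\p_t\delta\beta\cdot\psi F_p$ is at most
$$C(\sigma+\e(u))\|\delta u\|+C_B\|\delta\beta\|+C\|m\p_t^2\delta\beta\|+C\sum_{k=1}^2\|(m\p_t)^k\delta w\|_{\N^{2-k}} .$$
\item For $|y|\ge2R_0$, $m(\Gamma(g(u))-\Gamma(\gamma))$ is bounded by $C_B$ in $S^{-2}\U$. On bounded sets of $y$, $m\Gamma(g(u))$ differs by $O(d)$ in $\U$ from the Christoffel symbols of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that $\rr^{-2}\gamma^{\rem}$, $\rr^{-1}\p\gamma^{\rem}$ and $\p^2\gamma^{\rem}$ lie in $\U$ for $|y|\ge R_0$, with norms $\lesssim\|\gamma\|_2$. The last of them is $\p^2\gamma$ plus an element of $S^0$, so Lemma \ref{algebra}(2) applies. The other two are bounded by Taylor's theorem. Their $y$-derivatives are combinations of the three quantities with coefficients in $S^{-1}$, so the claim follows by induction on the number of derivatives.

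Now consider the scaled jet $J=(g,\rr\p g,\rr^2\p^2g)$ of $g=g^{\mathrm{cell}}$ at a time $t$. By homogeneity $\rr^2\GG(g)=\FF(J)$ for a fixed analytic function $\FF$. We write
$$J=J_0+\rr J_1+\rr^2J_2 .$$
Here $J_0$ is the scaled jet of the stationary metric $H$. The term $\rr J_1$ is the scaled jet at $\tau=0$ of $m(\tau\p_AH\cdot P_0+H'P+\beta\cdot\dot g)$, where $\p_t=m^{-1}\p_\tau$ and $A,P,\beta$ are frozen at time $t$. Both $J_0$ and $J_1$ lie in $S^0$, and $J_1$ is linear in $(P,\beta)$. Differentiating \eqref{ansatz} and using $\p_tA=P_0$, we find that $J_2\in\U$ is a sum of terms of three kinds:
\begin{itemize}
\item terms linear in $\p_t^2A$, $\p_t\beta$, $m\p_t^2\beta$, the three quantities built from $P^\sharp$, the three built from $\gamma^{\rem}$, or $\varrho^{k+|\alpha|-2}(m\p_t)^k\p_y^\alpha w$ with $k+|\alpha|\le2$; their coefficients lie in $S^0$ and depend on $u$ only through $(A,\nu)$;
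\item terms quadratic in $(P,\beta)$ with such coefficients;
\item terms with an additional factor $\rr\lesssim d$.
\end{itemize}
The metric $H$ is vacuum, so $\FF(J_0)=0$. Lemma \ref{firstorder} gives $D\FF(J_0)J_1=0$. By Taylor's formula,
\begin{equation}\label{taylor}
\EE(g^{\mathrm{cell}})=D\FF(J_0)J_2+\tfrac12D^2\FF(J_0)(J_1,J_1)+\Lambda\sqrt{-\det H}\,H^{-1}+\rr\,\mathcal R,
\end{equation}
where $\mathcal R$ is an analytic function of $(\rr,J_0,J_1,J_2)$.

For $|y|\ge R_0$ the same computation applies to $\gamma=A+my^jP^\sharp_j+\gamma^{\rem}$. Since $H-A$ and $\dot g$ lie in $S^{-1}$, and $H'P-y^jP_j\in S^0$, the two sets of jets $J_k$ differ by elements of $S^{-1}\U$ and by the terms containing $w$. The latter lie in $\N^0$ and have fixed support. This gives (4). Subtract $1-\chi$ times the expansion of $\EE(\gamma)$ from \eqref{taylor}, and multiply by $\psi$. By \eqref{tails}, the terms with a factor $\rr$ are $O(d)$ in $\N^0$. We let $N$ be the sum of the others.

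In $DN\,\delta\gamma$, the norm $\|\delta\gamma\|_2$ is needed only for terms of the first kind, in which the coefficients are not differentiated. These contribute an element of $S^{-1}\U$ of norm $\lesssim\|\delta\gamma\|_2$. All other terms involve only $\delta A$ and $\delta P$. This proves (2). The unknowns $w$ and $\beta$ enter $N$ through
$$D\GG(H)w+\psi\,\p_t\beta\cdot D\GG(H)(\tau\dot g),$$
where $w$ is treated as stationary, and otherwise only through $m\p_tw$, $m^2\p_t^2w$, $m\p_t^2\beta$ and the terms quadratic in $(P,\beta)$. Since $\|A-\gd(0,p)\|+\|\nu\|\lesssim\sigma+\e(u)$, this proves (3).

It remains to estimate $\EE(g(u))-\psi\EE(g^{\mathrm{cell}})-(1-\psi)\EE(\gamma)$, which is supported where $|x-p|\approx d$. There $g^{\mathrm{cell}}-\gamma=H-A+O(d^3)$ is a smooth function of $(x-p)/d$ of size $d^2$. Its first two time derivatives are also $O(d^2)$, and $\gamma-A=O(d)$. Up to $O(d)$ we are left with $\Theta=D\GG(A)(\psi(H-A))$, taken away from $x=p$, with $A$ frozen. This has the form stated in (1). The tensor $H-A$ is the linearized field of a point mass: extended homogeneously, it satisfies
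$$D\GG(A)(H-A)=8\pi m(1+\nu)\,\delta_p\;\p_t\otimes\p_t .$$
The compactly supported distribution $D\GG(A)(\psi(H-A))$ has integral zero, and this gives the value of $\int\phi$.
\end{proof}

By Lemma \ref{algebra}(3) and (4), it follows that
\begin{equation}\label{weak}
\big\|E(u)-\EE(\gamma)+8\pi\mu(1+\nu)\,\p_t\otimes\p_t\big\|_{-1}=O(d),
\end{equation}
and the same holds for the derivative in $u$. In particular, by Lemma \ref{algebra}(1),
\begin{equation}\label{start}
\|E(0)\|\le C_0,\qquad \|E(u)\|\le C_B,\qquad \|E(u)\|_{-1}\le C_B\|u\|_{\wk}+O(d),
\end{equation}
where $C_0$ depends only on $\gd$.

\section{Lattices of point sources: reducing the error}\label{sec:iteration}

We call a function \emph{real} if it is real for real arguments. The linear problems below have real coefficients and real data, so we may always replace a solution by its real part. We do so without further mention.

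\subsection{The linear problem away from the sources}

\begin{lemma}\label{farsolver}
Let $f^{ab}$ be a symmetric tensor on $\Omega_{\sigma'}\times\T$, and let $q^b=\p_af^{ab}$. There is a variation $\delta\gamma$ which preserves \eqref{geodesic} and satisfies
$$\|\delta\gamma\|_2\lesssim\|f\|+\|q\|_{-1},\qquad \|\delta\gamma\|_1\lesssim\|f\|_{-1}+\|q\|_{-2},$$
$$\|D\EE(\gd)\delta\gamma+f\|\lesssim\sigma\|f\|+\|f\|_{-1}+\|q\|_{-1}.$$
\end{lemma}

\begin{proof}
{\sc Constant coefficients.} Fix $A=\gd(0,x_0)$ and consider a single Fourier mode $\xi\ne0$. Since $dt$ and $\p_t$ are timelike,
$$\Box_A=A^{00}(\p_t-i\omega_+)(\p_t-i\omega_-),\qquad \pm\omega_\pm\approx|\xi| .$$
The weight in \eqref{bloch} replaces $-i\omega_\pm$ by $\kappa|\theta|-i\omega_\pm$, and $|\theta|\le|\xi|$. For small $\kappa$, and $x_0$ in a complex neighborhood of $\T$, Lemma \ref{ode} applies to both factors. We obtain a right inverse $\Box_A^{-1}$ which gains two derivatives in $(t,x)$.

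Put $X_1=\Box_A^{-1}f$, $Y=\Box_A^{-1}q$ and $V^b=\p_aX_1^{ab}-Y^b$, so that $\Box_AV=0$. Let $\mathsf n=(0,-i\xi/|\xi|^2)$, so that $\mathsf n^a\p_a=1$ on our mode. Then
$$X^{ab}=X_1^{ab}-\mathsf n^aV^b-\mathsf n^bV^a+\mathsf n^a\mathsf n^b\,\p_eV^e$$
satisfies $\Box_AX=f$ and $\p_aX^{ab}=Y^b$. Using $\Box_AV=0$ to bound higher time derivatives of $V$, we get
$$|\xi|^2\|X\|+|\xi|\|\p_tX\|+\|\p_t^2X\|\lesssim\|f\|+\|q\|/|\xi| .$$
Let $h$ be the trace reversal of $2X/\sqrt{-\det A}$, with indices lowered by $A$. Then
$$D\GG(A)h=-f+\big(\p^aY^b+\p^bY^a-A^{ab}\p_eY^e\big),$$
and the last term has norm $\lesssim\|q\|/|\xi|$.

{\sc Variable coefficients.} This solution depends holomorphically on $x_0$, uniformly in $\xi$. We set $x_0=x$ and sum over $\xi\ne0$, and we again call the result $h$. Expanding in a Fourier series in $x_0$ shows that $h$ obeys the first two estimates of the lemma. It also obeys the third. Indeed, freezing $t=0$ in the principal part costs $C\sigma\|h\|_2$. The lower order terms, the derivatives in $x_0$ and the omitted mode $\xi=0$ cost $C(\|f\|_{-1}+\|q\|_{-2})$.

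{\sc The world lines.} We take $\delta\gamma=h+\Lie_Z\gd$. Now write $V=\p_tZ$ and lower its index with $\gd$. By \eqref{comoving}, the conditions \eqref{geodesic} are preserved exactly when
\begin{equation}\label{jacobi}
V_0=-\tfrac12h_{00},\qquad \p_t(V_j+h_{0j})=\tfrac12\p_jh_{00}-V^i(\p_i\gd_{0j}-\p_j\gd_{0i})
\end{equation}
on $\Pn$. No spatial derivative of $Z$ occurs here. We solve these equations on the lattice and extend $Z$ by interpolation.

All time integrations are done with $I_{\kappa|\theta|}$, which gains a factor $(\kappa|\theta|+1/\sigma)^{-1}$. For small $\sigma$ a Neumann series gives $V$. Restriction to $\Pn$ is bounded in $\|\cdot\|_k$, because $|\theta|\le|\xi|$. The gain in $|\theta|$ compensates for the derivative on $h_{00}$, and one more integration gives $Z$. Hence
$$\|Z\|_{k+1}\lesssim\|V\|_k\lesssim\|h\|_k,\qquad k=1,2 .$$
Finally $D\EE(\gd)\Lie_Z\gd=\Lie_Z\EE(\gd)$ has norm $\lesssim\|Z\|_1\lesssim\|h\|_1$.
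\end{proof}

\subsection{One step of the iteration}

\begin{proposition}\label{step}
There is a constant $C_1$, depending only on $\gd$, such that for every $B$ there exist $R,\sigma,c,\e_*,C_2>0$ with the following property for all large $n$. Let $u$ be real and defined on $\Omega_{\sigma'}$, where $\sigma/2+m/c\le\sigma'\le\sigma$. Put $E=E(u)$ and assume that
$$\|u\|\le B,\qquad \|u\|_{\wk}+\|E\|_{-1}\le\e_* .$$
Then there is a real $\delta u$ such that, on each $\Omega_{\sigma''}$ with $\sigma/2\le\sigma''\le\sigma'-m/c$,
$$\|E(u+\delta u)\|\le\tfrac12\|E\|,\qquad \|\delta u\|\le C_1\|E\|+C_2\|E\|_{-1},$$
$$\|\delta\gamma\|_1+\|\delta\nu\|\le C_2\big(\|E\|_{-1}+d\|E\|\big).$$
\end{proposition}

\begin{proof}
We make three successive corrections. They use one more parameter $\xi_0$, and the parameters are chosen in the order
$$B,\quad \xi_0,\quad R,\quad \sigma,\quad c,\quad \e_*,\quad n .$$
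We call a term \emph{negligible} if these choices make it an arbitrarily small multiple of $\|E\|$. We write $C'$ for constants depending only on $B$ and $\xi_0$. The effect of a correction is computed by integrating $DE$ along the corresponding segment. The estimates below show that on all three segments $\|u\|\le C_B$ and $\e(u)\le C'\e_*+O(d)$, so Lemma \ref{structure} applies. We shrink the square three times by $m/(3c)$; after each of these, $m\p_t$ costs a factor $Cc$.

\medskip
{\sc Step 1: long wavelengths.} At low frequencies we solve the constraints by changing the masses and the velocities of the sources. Let $f$ be the part of $(1-\chi)E$ with frequencies $|\xi|\le\xi_0$, and let $Q^a(x)=f^{0a}(0,x)$. By \eqref{bianchi}, Lemma \ref{structure}(4) and Lemma \ref{algebra}(3) we have $\|\p_tf^{0a}\|\le C'\|E\|$. So $\|f^{0a}-Q^a\|\le C'\sigma\|E\|$.

Solve \eqref{jacobi} with $h=0$, now at all points of $\T$, with $Z=0$ and $V^j=Q^j/8\pi\mu$ at $t=0$. Put $\delta\nu=Q^0/8\pi\mu-V^0|_{t=0}$. Since $\EE$ is a density,
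$$D\EE(\gd)\Lie_Z\gd=8\pi\mu\big((\p_aZ^a)\,\p_t\otimes\p_t-V\otimes\p_t-\p_t\otimes V\big).$$
At $t=0$, the tensor $D\EE(\gd)\Lie_Z\gd-8\pi\mu\,\delta\nu\,\p_t\otimes\p_t$ therefore has $0a$-components $-Q^a$ and no spatial components.

The slice $t=0$ is not characteristic. So the coefficient of $\p_t^2$ in $D\EE(\gd)$ maps tensors with $h_{0a}=0$ bijectively onto tensors with vanishing $0a$-components. We invert it at $t=0$, apply the inverse to $-f^{ij}$, and integrate twice from $t=0$. This defines a tensor $h$.

The first correction is $\delta u_1=(\Lie_Z\gd+h,\delta\nu,0,0)$, and $\|\delta u_1\|\le C'\|E\|_{-1}$. It solves the linearized dust equations at $\gd$ with right side $-f$, up to $C'\sigma\|E\|$. Linearizing at $\gamma$ instead changes the result by at most $C'\e_*\|E\|$ in $\|\cdot\|_{-1}$, by Lemma \ref{algebra}(1). By \eqref{weak}, the new error $E_1$ satisfies
$$\|E_1\|_{-1}\le\big(C/\xi_0+C'\sigma+C'\e_*+O(d)\big)\|E\| .$$
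Thus $C_B\|E_1\|_{-1}$ is negligible. We also have
\begin{equation}\label{E1}
\|E_1\|\le\|E\|+C'\|E\|_{-1},\qquad \|E_1\|_{-1}\le C'\|E\|_{-1}.
\end{equation}

\medskip
{\sc Step 2: away from the sources.} Split $E_1$ at scale $R$ and now put $f=E_1^{\out}$. Then $\|f\|\lesssim\|E_1\|$ and $\|f\|_{-1}\le\|E_1\|_{-1}+O(d)\|E_1\|$. Let $g$ be the current metric. By \eqref{bianchi}, the divergence $q=\p_af^{a\,\cdot}$ equals
$$-\Gamma(\gamma)f+\eta_R\Gamma(\gamma)\bar E_1-(1-\eta_R)\big(\Gamma(g)-\Gamma(\gamma)\big)E_1-\p_j\eta_R\,(E_1-\bar E_1)^{j\,\cdot}+\eta_R\,\p_t\bar E_1^{0\,\cdot}.$$
We estimate the first term by Lemma \ref{algebra}(1). For the others we shrink the square and use Lemma \ref{algebra}(3), together with Lemma \ref{structure}(4), \eqref{tails} and \eqref{split}. The result is
\begin{align*}
\|q\|_{-1}&\le C_B\|E_1\|_{-1}+\big(C_B/\log R+C_Rc+O(d)\big)\|E_1\|,\\
\|q\|_{-2}&\le C_B\|E_1\|_{-1}+O(d)\|E_1\| .
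\end{align*}
In particular $\|q\|_{-1}$ is negligible.

The second correction is the variation $\delta\gamma$ of Lemma \ref{farsolver}. Up to a negligible term $\|\delta\gamma\|_2\lesssim\|E_1\|$, while
\begin{equation}\label{dg1}
\|\delta\gamma\|_1\le C_B\|E_1\|_{-1}+O(d)\|E_1\| .
\end{equation}
We have
$$\|(D\EE(\gamma)-D\EE(\gd))\delta\gamma\|+\|D\Theta\,\delta\gamma\|\le C\e(u)\|\delta\gamma\|_2+C_B\|\delta\gamma\|_1,$$
which is negligible. By \eqref{decomp}, the new error is
$$E_2=E_1-(1-\chi)f+\delta N+\text{negligible terms},$$
where $\delta N$ is the change of $N$. The function $E_1-(1-\chi)f$ vanishes for $|y|\ge R^2$. By Lemma \ref{structure}(2), $(1-\eta_R)\delta N$ is negligible. Hence, if we split $E_2$ at scale $R^2$, then $E_2^{\out}$ is negligible, and so is the average $\bar E_2$. Up to a negligible term we also have $\|E_2\|\lesssim\|E_1\|$.

\medskip
{\sc Step 3: near the sources.} Now put $\eta=\eta_{R^2}$ and $f=E_2^{\inn}=\eta(E_2-\bar E_2)$. Then
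$$\dv_pf=\p_y\eta\cdot(E_2-\bar E_2)-\eta\dv_p\bar E_2+\eta\dv_pE_2 .$$
The first term is negligible in $\N^{-1}$ by \eqref{split}. So is the second, since it is $\bar E_2$ times a bounded element of $S^{-2}$. For the third we shrink the square and compare $\dv_p$ with $m\dv_g$, which annihilates $E_2$. By Lemma \ref{structure}(4), this term has norm at most $(C_R(c+\sigma+\e(u))+O(d))\|E_2\|$. So $\dv_pf$ is negligible.

Let $(\tilde w,z)=\mathcal S_pf$. The third correction is given by $\delta w=-\eta_{R^4}\tilde w$ and $\p_t\delta\beta=-z$, where we integrate by Lemma \ref{ode}, so that $\|\delta\beta\|\lesssim\sigma\|z\|$. Corollary \ref{nearsolver} gives
$$L_p\delta w+\p_t\delta\beta\cdot\psi F_p=-f+\eta_{R^4}\mathcal T_p\dv_pf-(\psi-\eta_{R^4})\,z\cdot F_p-[L_p,\eta_{R^4}]\tilde w .$$
The last three terms are negligible in $\N^0$. For the final two this is because $F_p\in S^{-2}$, and because the commutator has norm $\lesssim1/\log R$ from $\N^2$ to $\N^0$. After we shrink the square once more, the remainder in Lemma \ref{structure}(3) is negligible as well. The final error is therefore $E_2-f=E_2^{\out}$ plus negligible terms. So it is negligible, and it remains so on all smaller squares.

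The second and third corrections have norm $\lesssim\|E_1\|+\|E\|$, with a constant that depends only on $\gd$. The stated bounds on $\delta u$ now follow from \eqref{E1} and \eqref{dg1}.
\end{proof}

\subsection{Exponential accuracy}

\begin{proposition}\label{approx}
There exist $B,R,\sigma,\lambda>0$ and, for all large $n$, a real $u$ on $\Omega_{\sigma/2}$ with
$$\|u\|\le B,\qquad \|u\|_{\wk}\to0\ \text{ as }n\to\infty,\qquad \|E(u)\|\le Ce^{-\lambda/m}.$$
\end{proposition}

\begin{proof}
Take $B=2C_0C_1+1$ in Proposition \ref{step}. Start from $u_0=0$ and $\sigma_0=\sigma$, and put
$$u_{k+1}=u_k+\delta u_k,\qquad \sigma_{k+1}=\sigma_k-m/c-2^{-k-3}\sigma,\qquad 0\le k<k_*=\lfloor c\sigma/4m\rfloor .$$
Then $\sigma_k\ge\sigma/2$. As long as the hypotheses of the proposition hold, $\|E(u_k)\|\le2^{-k}C_0$. So the numbers
$$a_k=\|E(u_k)\|_{-1}+\|\delta u_k\|_{\wk}$$
are bounded by a fixed multiple of $2^{-k}$.

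On the other hand $a_k=O(d)$ for each fixed $k$, by induction. Indeed, if this holds for all smaller indices, then $\|E(u_k)\|_{-1}=O(d)$ by \eqref{start}. Proposition \ref{step} gives $\|\delta\gamma_k\|_1+\|\delta\nu_k\|=O(d)$. Cauchy's estimate across the extra margin $2^{-k-3}\sigma$ gives $\|\p_t^2\delta\gamma_k\|_{-1}=O(d)$. Here the factor $\kappa|\theta|$ produced by the weight is absorbed by $\langle\xi\rangle^{-1}$.

By dominated convergence $\sum_ka_k\to0$ as $n\to\infty$. Therefore $\|u_k\|\le2C_0C_1+o(1)$ and $\|u_k\|_{\wk}+\|E(u_k)\|_{-1}=o(1)$, uniformly in $k$. The hypotheses thus persist up to $k=k_*$, and we take $u=u_{k_*}$.
\end{proof}

\section{Vacuum spacetimes and their limits}\label{sec:exact}

Let $\tilde g=g(u)$ with $u$ from Proposition \ref{approx}. Choose $r_-<r_1''<r_1'<r_1$, and restrict $\tilde g$ to the real region $|t|\le\sigma/4$, $|y|\ge r_1''$. From \eqref{ansatz} and $\|\gamma-\gd\|_1+\|\nu\|\to0$ we see that $\tilde g$ has properties (2) and (3) of Theorem \ref{main}. The model metric in (2) is $H_{\gd(t_0,p),0}$.

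We now use the coordinates $(t/m,x/m)$ and the metric $m^{-2}\tilde g$, which has the same components. These components are bounded in $C^s$, uniformly in $n$. This follows from the Sobolev inequality, the maximum principle on $\D$ and Cauchy's estimate in $t$. In the same way, the vacuum equations hold up to $Ce^{-\lambda/m}$ in $C^{s-2}$. The slices $t=\mathrm{const}$ are uniformly spacelike. After mollifying at a sufficiently small scale we may assume that $\tilde g$ is smooth.

\subsection{Solving the constraints}
We use the method of Corvino and Schoen \cite{CS}, and a very crude estimate suffices.

\begin{lemma}\label{constraints}
Let $(h,k)$ be the data of $m^{-2}\tilde g$ on a slice $t=t_0$, $|t_0|\le\sigma/8$. For large $n$ there are smooth vacuum data on $\Sigma_n$ within $e^{-\lambda/2m}$ of $(h,k)$ in $H^{10}\times H^{10}$.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the part of the slice where $|y|\ge r_1'$, and let $\mathcal D$ be the linearized constraint operator at $(h,k)$. Its adjoint acts on pairs $\Xi=(N,X)$ of a function and a vector field. It determines $\nabla^2N$ and $\Lie_Xh$ up to lower order terms. Solutions of $\mathcal D^*\Xi=0$ obey a closed system of ordinary differential equations along curves, so they have the unique continuation property.

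Let $B_1,B_2$ be balls of a small fixed radius, each containing the center of the other. We claim that
$$\|\Xi\|_{H^2\times H^1(B_1\cup B_2)}\le C\big(\|\mathcal D^*\Xi\|_{L^2(B_1\cup B_2)}+\|\Xi\|_{L^2(B_1)}\big).$$
With $B_1\cup B_2$ in the last term this is Korn's inequality. If the claim failed, then Rellich's lemma and the uniform bounds on $(h,k)$ would give a non-zero solution of a limiting equation $\mathcal D^*\Xi=0$ which vanishes on $B_1$. That is impossible.

Let $\Xi\in H_0^2\times H_0^1(\Sigma')$, extended by zero to $|y|>r_1''$. Every point can be reached by a chain of at most $Cd/m$ balls, starting from a ball on which $\Xi=0$. Iterating the claim and summing over $O(m^{-3})$ balls gives
$$\|\Xi\|_{H^2\times H^1}\le e^{Cd/m}\|\mathcal D^*\Xi\|_{L^2}.$$
So the Dirichlet problem for $\mathcal D\mathcal D^*$ is coercive. By the Lax-Milgram lemma and elliptic regularity for this Douglis-Nirenberg system, $\mathcal D:H^{10}\times H^{10}\to H^8\times H^9$ has the right inverse $\mathcal D^*(\mathcal D\mathcal D^*)^{-1}$, of norm at most $e^{Cd/m}$.

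The constraints are violated by at most $Cm^{-3/2}e^{-\lambda/m}$ in $H^8\times H^9$, and their non-linear part obeys a uniform quadratic estimate. Since $d\to0$, the contraction principle gives a solution $(h,k)+\mathcal D^*\Xi$ of the stated size. The pair $\Xi$ solves an elliptic system with smooth coefficients. It is therefore smooth in the interior of $\Sigma'$, which contains $\Sigma_n$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
Let $T\le\sigma/8$. We evolve the data of Lemma \ref{constraints} from $t=-T$, in wave map gauge relative to $m^{-2}\tilde g$. The difference $v$ between the solution and $m^{-2}\tilde g$ satisfies a quasilinear wave system with uniformly bounded coefficients. Its data and its source are at most $Ce^{-\lambda/2m}$, in $H^9\times H^8$ and $H^8$ respectively.

While $v$ is small, the metric near $|y|=r_1<2$ is close to $g_S$. The boundary cylinders are then spacelike future boundaries, foliated by trapped spheres. No boundary condition is needed, and the boundary terms in the energy estimates have the favorable sign. The standard energy estimate gives
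$$\|(v,m\p_tv)(t)\|_{H^9\times H^8}\le C_3\,e^{C_3(t+T)/m}\,e^{-\lambda/2m}$$
for as long as the left side is small, with $C_3$ independent of $n$ and $T$. Choose $T\le\lambda/8C_3$. Then the solution exists and is smooth for $|t|\le T$, and $v$ is at most $Ce^{-\lambda/4m}$ in $C^2$.

The constraints hold initially, so the gauge condition propagates and the solution is vacuum. We scale it back and call it $g_n$. Past-directed causal curves cannot leave through the cylinders, so $t=-T$ is a Cauchy surface. This proves (1). Properties (2) and (3) hold for $\tilde g$, and an exponentially small change does not affect them. The convergence in $W^{1,q}$ follows by integration, since $d^{-3}\int_m^d(m/\delta^2)^q\,\delta^2\,d\delta\to0$ for $q<2$. \qed

\subsection{The proof of Corollary \ref{GH}}
Let $\mathcal V_n\subseteq\Sigma_n$ be the set where $\mathrm{dist}(x,\Pn)>d^2$. The metrics induced by $g_n$ are uniformly equivalent to the Euclidean metric on $\Sigma_n$. On $\mathcal V_n$ they agree with the metric induced by $\gd$ up to a factor $1+o(1)$.

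We compare distances as in \cite[Lemma 6.2]{BS}. A curve of bounded length meets $O(1/d)$ of the removed balls, and going around each costs $O(d^2)$. So the distance functions of the two slices differ by $o(1)$ on $\mathcal V_n$. Every point of either slice lies within $O(d^2)$ of $\mathcal V_n$, and this proves Gromov-Hausdorff convergence.

Diameters and volumes are bounded, $\p\mathcal V_n$ has area $O(d)$, and the complements of $\mathcal V_n$ have volume $O(d^3)$. Under these conditions the estimate of Lakzian and Sormani \cite{LS}, as stated in \cite[Theorem 7.1]{BS}, shows that the intrinsic flat distance tends to zero. \qed

\begin{thebibliography}{99}
\bibitem{BS} T. Benko and I. Stavrov Allen, \emph{Brill-Lindquist-Riemann sums and their limits}, arXiv preprint, 2021.
\bibitem{BHL} E. Bentivegna, T. Clifton, J. Durk, M. Korzy\'nski and K. Rosquist, \emph{Black-hole lattices as cosmological models}, arXiv:1801.01083.
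\bibitem{Bu} G. A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989), 90--96.
\bibitem{CS} J. Corvino and R. Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. 73 (2006), 185--217.
\bibitem{GL} V. G. Gelfreich and V. F. Lazutkin, \emph{Splitting of separatrices: perturbation theory and exponential smallness}, Russian Math. Surveys 56 (2001), 499--558.
\bibitem{GrW} S. E. Gralla and R. M. Wald, \emph{A rigorous derivation of gravitational self-force}, Class. Quantum Grav. 25 (2008), 205009.
\bibitem{GW} S. R. Green and R. M. Wald, \emph{A new framework for analyzing the effects of small scale inhomogeneities in cosmology}, Phys. Rev. D 83 (2011), 084020.
\bibitem{Hi} P. Hintz, \emph{Gluing small black holes along timelike geodesics I, II, III}, arXiv:2306.07409, 2408.06712, 2408.06715.
\bibitem{HL} C. Huneau and J. Luk, \emph{High-frequency solutions to the Einstein equations}, Class. Quantum Grav. 41 (2024), 143002.
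\bibitem{Ko} M. Korzy\'nski, \emph{Backreaction and continuum limit in a closed universe filled with black holes}, arXiv:1312.0494.
\bibitem{LS} S. Lakzian and C. Sormani, \emph{Smooth convergence away from singular sets}, Comm. Anal. Geom. 21 (2013), 39--104.
\bibitem{LR} P. G. LeFloch and L. Rozoy, \emph{Schwarzschild-de Sitter space is not rigid}, arXiv:2611.31019.
\bibitem{LW} R. W. Lindquist and J. A. Wheeler, \emph{Dynamics of a lattice universe by the Schwarzschild-cell method}, Rev. Mod. Phys. 29 (1957), 432--443.
\bibitem{MP} K. Martel and E. Poisson, \emph{Gravitational perturbations of the Schwarzschild spacetime: a practical covariant and gauge-invariant formalism}, Phys. Rev. D 71 (2005), 104003; section numbers refer to arXiv:gr-qc/0502028.
\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.
\bibitem{Ne} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984), 133--139.
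\bibitem{ST} O. Sarbach and M. Tiglio, \emph{Gauge invariant perturbations of Schwarzschild black holes in horizon-penetrating coordinates}, Phys. Rev. D 64 (2001), 084016.
\bibitem{Wan} J. Wan, \emph{Scalar curvature flexibility in the Riemannian Burnett compactness class}, arXiv:2608.08707.
\end{thebibliography}

\end{document}
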